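\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\Ml}{\mathcal M_{\mathrm{loc}}}
\newcommand{\T}{\mathcal T}
\newcommand{\pp}{{p(\cdot)}}
\newcommand{\cpp}{{p'(\cdot)}}
\newcommand{\Lp}{L^{p(\cdot)}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Endpoint inequalities for the spherical maximal operator]
{Endpoint norm inequalities for the spherical maximal operator and the variable Lebesgue spaces}
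\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that in every dimension $n\geq 2$ the local spherical maximal operator is of strong type at the critical vertex of Schlag's polygon. This was the only pair of exponents for which its boundedness from $L^p$ to $L^q$ was undecided. We then find the exact range of sparse bounds for the full operator, including the boundary. As a consequence we characterize the log-H\"older continuous exponents $\pp$ for which the spherical maximal operator is bounded on $\Lp$. In particular, the conjectured range $p_+\leq np_-$ is correct if and only if $p_-\geq \frac{n^2+1}{n(n-1)}$.
\end{abstract}

\maketitle

\section{Introduction}

The spherical maximal operator on $\R^n$, $n\geq2$, is defined by
\[ \M f(x)=\sup_{t>0}|A_tf(x)|, \qquad A_tf(x)=\int_{S^{n-1}}f(x-ty)\,d\sigma(y), \]
where $\sigma$ is normalized surface measure. By theorems of Stein~\cite{stein76} for $n\geq 3$ and Bourgain~\cite{bourgain86} for $n=2$, it is bounded on $L^p$ exactly when $p>\frac n{n-1}$. Our starting point is the same question in the variable Lebesgue spaces $\Lp$, whose norm is
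\[ \|f\|_\pp=\inf\left\{\lambda>0:\int_{\R^n}\left(\frac{|f(x)|}{\lambda}\right)^{p(x)}dx\leq1\right\}. \]

The Hardy--Littlewood maximal operator $M$ is by now well understood on these spaces and on their weighted versions: see~\cite{CF} and the recent papers~\cite{GOR,lerner}. If $\pp$ is log-H\"older continuous and $1<p_-\leq p_+<\infty$, then $M$ is bounded however large the ratio $p_+/p_-$ may be. The extrapolation theorems of Cruz-Uribe and Wang~\cite{CW} carry this over to most of the classical operators. The spherical maximal operator is an exception. For $n\geq3$, Fiorenza, Gogatishvili and Kopaliani~\cite{FGK} showed that $\M$ is bounded on $\Lp$ when
\[ \frac n{n-1}<p_-\leq p_+<(n-1)p_-, \]
and that the condition $p_+\leq np_-$ is necessary. Cruz-Uribe and Wang~\cite[Section~3]{CW} recovered the positive result by limited range extrapolation, and recorded the conjecture that the bound $p_+\leq np_-$ is sharp.

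A sphere centered where $\pp$ is large can pass through a region where $\pp$ is small. Behind this conjecture, therefore, lies the problem of finding all $p$ and $q$ for which the local operator
\[ \Ml f(x)=\sup_{1\leq t\leq2}|A_tf(x)| \]
maps $L^p$ to $L^q$. Schlag~\cite{schlag} and Schlag and Sogge~\cite{SS} showed that the admissible points $(1/p,1/q)$ form a polygon, but did not determine its boundary. Lee~\cite{lee} obtained the boundary estimates with the exception of one vertex,
\begin{equation}\label{eqn:vertex}
 p_n=\frac{n^2+1}{n(n-1)},\qquad q_n=np_n=\frac{n^2+1}{n-1},
\end{equation}
where he proved a restricted weak type inequality. As far as we know, the strong type inequality at this vertex has remained open in every dimension; see~\cite{AHRS} for later work in this area. In the plane it is the $L^{5/2}\to L^5$ bound for the circular maximal operator. The same polygon governs the weighted theory: Lacey~\cite{lacey} proved that $\M$ satisfies sparse bounds in its interior and none outside its closure. His proof, like the general theory in~\cite{BRS1}, needs a gain in regularity that is not available on the critical edges.

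\medskip

In this paper we resolve these endpoint problems. We prove the strong type inequality at the vertex~\eqref{eqn:vertex}, and we show that a sparse bound holds at every point off the diagonal where $\Ml$ is bounded. We then give a necessary and sufficient condition on a log-H\"older continuous exponent for $\M$ to be bounded on $\Lp$. The main new ingredient is a bilinear inequality which shows that the maximal functions of two waves with different frequencies cannot both be nearly extremal on the same set.

The paper is arranged as follows. Section~\ref{section:main} contains the definitions and the statements of our theorems. In Section~\ref{section:applications} we record the examples that limit the range of exponents, and we derive some weighted inequalities. In Section~\ref{section:general} we describe our approach and collect the tools it requires. The theorems are proved in Section~\ref{section:proofs}.

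\section{Main Theorems}\label{section:main}

We first fix some conventions. If $f\in L^p$ with $p>\frac n{n-1}$, then by the theorems of Stein and Bourgain $t\mapsto A_tf(x)$ is continuous for almost every $x$. Hence $\M f$ is measurable and independent of the Borel representative of $f$, and the supremum may be taken over rational $t$. Cubes have sides parallel to the axes, $\ell(Q)$ is the side length of $Q$, and
\[ \langle f\rangle_{p,Q}=\left(\frac1{|Q|}\int_Q|f|^p\,dx\right)^{1/p}. \]
The constants $C,\,c,\,\epsilon>0$ may change from line to line. They never depend on the functions, or on the frequencies and scales that we sum over.

\begin{definition}\label{defn:T}
Let $\T$ be the set of points $(1/p,1/q)$, $1\leq p\leq q\leq\infty$, such that
\begin{equation}\label{eqn:T}
 p>\frac n{n-1},\qquad \frac1p\leq\frac nq,\qquad \frac{n+1}p\leq(n-1)\left(1+\frac1q\right).
\end{equation}
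\end{definition}

The last two inequalities are both equalities precisely when $(p,q)=(p_n,q_n)$. What was known about the local operator is the following.

\begin{theorem}[\cite{schlag,SS,lee}]\label{thm:known}
If $\Ml:L^p\to L^q$, then $(1/p,1/q)\in\T$. Conversely, if $(1/p,1/q)\in\T$ and $(p,q)\neq(p_n,q_n)$, then $\Ml:L^p\to L^q$. Moreover, $\Ml:L^{p_n,1}\to L^{q_n,\infty}$.
\end{theorem}

Our first result supplies the missing case.

\begin{theorem}\label{thm:vertex}
For every $n\geq2$,
\begin{equation}\label{eqn:main}
 \|\Ml f\|_{q_n}\leq C\|f\|_{p_n}.
\end{equation}
Consequently, $\Ml:L^p\to L^q$ if and only if $(1/p,1/q)\in\T$.
\end{theorem}

\medskip

Our second result concerns the full operator. A family $\mathcal S$ of cubes is $\eta$-sparse if there are disjoint sets $E_Q\subset Q$, $Q\in\mathcal S$, with $|E_Q|\geq\eta|Q|$.

\begin{definition}
We say that $\M$ satisfies a $(p,q')$ sparse bound if there exist $C,\,\eta>0$ with the following property. For all bounded $f,\,g$ of compact support there is an $\eta$-sparse family $\mathcal S$ such that
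\[ \int_{\R^n}\M f\,|g|\,dx\leq C\sum_{Q\in\mathcal S}|Q|\langle f\rangle_{p,Q}\langle g\rangle_{q',Q}. \]
\end{definition}

\begin{theorem}\label{thm:sparse}
Given $1\leq p<q\leq\infty$, $\M$ satisfies a $(p,q')$ sparse bound if and only if $(1/p,1/q)\in\T$.
\end{theorem}

\begin{remark}
In the interior of $\T$ this is Lacey's theorem~\cite{lacey}. The new cases are the two edges that meet at $(1/p_n,1/q_n)$, together with the vertex itself. Endpoint sparse bounds for certain Fourier multipliers were proved by Beltran, Roos and Seeger~\cite{BRS2}.
\end{remark}

\medskip

To state our third result we need a few more definitions; we follow~\cite{CF}. Given $\pp:\R^n\to[1,\infty)$ and a set $E$, let $p_-(E)$ and $p_+(E)$ be the essential infimum and supremum of $\pp$ on $E$. We omit $E$ when $E=\R^n$. We write $\pp\in LH$ if there are constants $C_0,\,C_\infty,\,p_\infty$ such that
\begin{equation}\label{eqn:LH}
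 |p(x)-p(y)|\leq\frac{C_0}{-\log|x-y|}\quad\text{for }|x-y|<\tfrac12,\qquad
 |p(x)-p_\infty|\leq\frac{C_\infty}{\log(e+|x|)}.
\end{equation}
Such an exponent is bounded and uniformly continuous.

\begin{theorem}\label{thm:variable}
Given $n\geq2$ and $\pp\in LH$, $\M$ is bounded on $\Lp$ if and only if
\begin{equation}\label{eqn:variable}
 p_->\frac n{n-1},\qquad p_+\leq np_-,\qquad \frac{n+1}{p_-}\leq(n-1)\left(1+\frac1{p_+}\right).
\end{equation}
\end{theorem}

\begin{remark}
If $p_-\geq p_n$, then the third condition follows from the second. In this range the conjecture in~\cite{CW} is true, and equality $p_+=np_-$ is allowed. If $\frac n{n-1}<p_-<p_n$, then the conjectured range is too large, and the correct bound is
\[ p_+\leq\frac{(n-1)p_-}{n+1-(n-1)p_-}<np_-. \]
\end{remark}

\begin{remark}
When all the inequalities in \eqref{eqn:variable} are strict, boundedness can be obtained by combining Lacey's theorem with limited range extrapolation~\cite{CW}. That method requires an open range and so cannot reach the boundary. At the corner $p_-=p_n$, $p_+=q_n$ there is no way to avoid Theorem~\ref{thm:vertex}: if $\pp$ equals $p_n$ on one ball and $q_n$ on another, then boundedness on $\Lp$ contains a localized form of \eqref{eqn:main}.
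\end{remark}

\section{Examples and Weighted Norm Inequalities}\label{section:applications}

In this section we first give the necessary conditions in the form we will need. We then apply Theorem~\ref{thm:sparse} to weighted spaces.

\subsection*{Three examples}
The examples in the next proof are classical; see~\cite{stein76,schlag,SS}.

\begin{lemma}\label{lemma:examples}
Let $B_1,\,B_2$ be balls with disjoint closures and let $1\leq p\leq q\leq\infty$. Suppose that $\|\M f\|_{L^q(B_2)}\leq C\|f\|_p$ for all bounded $f$ supported in $B_1$. Then $(1/p,1/q)\in\T$.
\end{lemma}

\begin{proof}
After a similarity we may assume that $B_1$ is centered at $0$ and $B_2$ at $e_n$. Write $x=(x',x_n)$ and let $\delta>0$ be small.

First let $f$ be the characteristic function of $\{y\in B_1:||y-e_n|-1|<\delta\}$. Then $A_1f\geq c$ on $B(e_n,\delta/2)$. Thus $\delta^{n/q}\leq C\delta^{1/p}$, which gives the second condition in \eqref{eqn:T}.

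Next let $f$ be the characteristic function of $\{|y'|<2\delta^{1/2},\ |y_n|<2\delta\}$. Taking $t=x_n$ we get
\begin{equation}\label{eqn:knapp}
 \M f(x)\geq c\,\delta^{(n-1)/2}\qquad\text{if } |x'|<\delta^{1/2},\ |x_n-1|<c.
\end{equation}
Thus $\delta^{\frac{n-1}2(1+\frac1q)}\leq C\delta^{\frac{n+1}{2p}}$, which gives the third condition.

Finally, let
\begin{equation}\label{eqn:stein}
 f_N(y)=\min\left(N,\frac{|y|^{1-n}}{\log(1/|y|)}\right)\chi_{\{|y|<c\}}(y).
\end{equation}
These functions are uniformly bounded in $L^p$ if $p\leq\frac n{n-1}$. But $A_{|x|}f_N(x)$ increases to infinity for every $x\neq0$. This gives the first condition.
\end{proof}

\subsection*{Weighted inequalities}
Given a weight $w$, let $\|f\|_{\Lp(w)}=\|fw\|_\pp$. We say that $w\in A_\pp$ if
\[ \sup_B|B|^{-1}\|w\chi_B\|_\pp\|w^{-1}\chi_B\|_\cpp<\infty, \]
the supremum being over all balls. If $\pp\in LH$ and $p_->1$, then $1\in A_\pp$, and $M$ is bounded on $\Lp(w)$ for every $w\in A_\pp$~\cite{CF,CFN}.

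\begin{corollary}\label{cor:weighted}
Let $(1/r,1/s)\in\T$ and let $\pp\in LH$ satisfy $r<p_-\leq p_+<s$. If $w^r\in A_{\pp/r}$ and $w^{-s'}\in A_{\cpp/s'}$, then $\M$ is bounded on $\Lp(w)$. In particular, it is bounded on $\Lp$.
\end{corollary}

\begin{proof}
Let $M_rf=M(|f|^r)^{1/r}$. For bounded $f,\,g$ of compact support, by Theorem~\ref{thm:sparse} and H\"older's inequality,
\begin{align*}
 \int_{\R^n}\M f\,|g|\,dx&\leq C\sum_{Q\in\mathcal S}|E_Q|\langle f\rangle_{r,Q}\langle g\rangle_{s',Q}\leq C\int_{\R^n}M_rf\,M_{s'}g\,dx\\
 &\leq C\|M(|f|^r)w^r\|_{\pp/r}^{1/r}\|M(|g|^{s'})w^{-s'}\|_{\cpp/s'}^{1/s'}\leq C\|fw\|_\pp\|gw^{-1}\|_\cpp.
\end{align*}
The result follows by duality and monotone convergence.
\end{proof}

\begin{remark}
Theorem~\ref{thm:sparse} also extends the quantitative weighted estimates to the boundary of $\T$. By~\cite[Proposition~6.4]{BFP}, if $(1/r,1/s)\in\T$ and $r<p<s$, then the norm of $\M$ on $L^p(v\,dx)$ is at most
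\[ C\big([v]_{A_{p/r}}[v]_{RH_{(s/p)'}}\big)^{\max\left(\frac1{p-r},\frac{s-1}{s-p}\right)}. \]
\end{remark}

In connection with the conjecture on $\Lp$, the authors of~\cite{CW} recall a question of Cowling, Garc\'{\i}a-Cuerva and Gunawan~\cite{CGG}: whether one can take weights of the form $u^{(n-1)/n}$ with $u\in A_1$. The answer has the same threshold. The proof uses only the interior of $\T$, and so already follows from~\cite{lacey}; we include it for completeness.

\begin{corollary}
Given $1<p<\infty$, $\M$ is bounded on $L^p(u^{(n-1)/n}dx)$ for every $u\in A_1$ if and only if $p\geq p_n$.
\end{corollary}

\begin{proof}
Let $p\geq p_n$ and $v=u^{(n-1)/n}$. Since $u^{1+\epsilon}\in A_1$ for some $\epsilon>0$, there is $s$, $p<s<np$, with $v^{(s/p)'}\in A_1$. The pair $(p,s)$ satisfies \eqref{eqn:T} with strict inequalities, so $(1/r,1/s)\in\T$ for some $r<p$. For $w=v^{1/p}$ the conditions in Corollary~\ref{cor:weighted} say that $v\in A_{p/r}$ and $v^{(s/p)'}\in A_{(p'/s')'}$ in the classical sense. Both of these weights are in $A_1$, so the corollary applies.

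Conversely, let $\mu$ be length measure on the segment $\{x'=0,\ |x_n-1|\leq1/2\}$. For $0<\theta<1$, $u=(M\mu)^\theta\in A_1$. This weight is bounded near the origin, and $u\geq c\delta^{-\theta(n-1)/2}$ on the set in \eqref{eqn:knapp}. Testing on that example gives $p(n-1)\geq2+\theta(n-1)^2/n$. Letting $\theta\to1$ we get $p\geq p_n$.
\end{proof}

\section{The General Approach to the Endpoint}\label{section:general}

We normalize the Fourier transform by $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}\,dx$. Fix a smooth radial function $\varphi$ which equals $1$ for $|\xi|\leq1$ and $0$ for $|\xi|\geq2$. Let $P_0=\varphi(D)$ and $P_j=\varphi(2^{-j}D)-\varphi(2^{1-j}D)$ for $j\geq1$, and define
\[ \M_jf(x)=\sup_{1\leq t\leq2}|A_tP_jf(x)|,\qquad j\geq0. \]
Each $\M_j$ maps $L^{p_n}$ to $L^{q_n}$ with a norm that is bounded but does not decay in $j$. The whole difficulty is to sum these operators. Lee used an interpolation argument of Bourgain~\cite{bourgain85}, which gives restricted weak type.

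To see what more is needed, consider the examples that interpolate between the first two in Lemma~\ref{lemma:examples}. At frequency $\lambda$ they make the maximal function large on a tube of width $(\lambda\theta)^{-1}$ and length $(\lambda\theta^2)^{-1}$, where $\lambda^{-1/2}\leq\theta\leq1$. At the vertex all of them are extremal. Tubes that come from different frequencies can have the same measure, so distribution functions alone do not separate them. But in that case they have different lengths. We turn this observation into a proof in three steps.
\begin{enumerate}
\item A $TT^*$ argument shows that a large subset of a level set of the low frequency piece must concentrate in one cube of a definite size.
\item Local energy decay shows that the high frequency piece is small on every cube of that size. This gives exponential decay in $|j-k|$ for the product $\M_jf\cdot\M_kg$.
\item The decay lets us add the pieces as if they had disjoint supports.
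\end{enumerate}
The localization in the first step goes back to Tomas~\cite{tomas}, and is familiar from $\epsilon$-removal arguments~\cite{tao}. The last step is a standard device in proofs of refined Strichartz inequalities; see~\cite{KV}. We use it in the following form.

\begin{lemma}\label{lemma:sum}
Let $2<q<\infty$ and $\epsilon>0$. Suppose that the functions $F_j\geq0$ and the constants $c_j\geq0$ satisfy $\|F_jF_k\|_{q/2}\leq2^{-\epsilon|j-k|}c_jc_k$ for all $j,\,k$. Then
\[ \Big\|\sum_jF_j\Big\|_q^q\leq C\sum_jc_j^q. \]
\end{lemma}

\begin{proof}
Fix an integer $m\geq q$. Then
\[ \Big(\sum_jF_j\Big)^q\leq\Big(\sum_jF_j^{q/m}\Big)^m\leq m!\sum_{j_1\leq\cdots\leq j_m}\prod_{i=1}^mF_{j_i}^{q/m}. \]
Taking $j=k$ in the hypothesis gives $\|F_j\|_q\leq c_j$. Hence, by H\"older's inequality,
\[ \int\prod_{i=1}^mF_{j_i}^{q/m}\,dx\leq\|F_{j_1}F_{j_m}\|_{q/2}^{q/m}\prod_{1<i<m}\|F_{j_i}\|_q^{q/m}\leq2^{-\epsilon q(j_m-j_1)/m}\sum_{i=1}^mc_{j_i}^q. \]
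If one index is fixed and $j_m-j_1=l$, there are at most $(2l+1)^{m-1}$ choices for the others. Summing over $l$ completes the proof.
\end{proof}

\medskip

We also need the known estimates for a single frequency. The kernel $K_{t,j}$ of $A_tP_j$ is the convolution of the measure on a sphere with a Schwartz function at scale $2^{-j}$. Therefore, for $1\leq t\leq2$,
\begin{equation}\label{eqn:kernel}
 |K_{t,j}(y)|+2^{-j}|\nabla K_{t,j}(y)|\leq C2^j\big(1+2^j\big||y|-t\big|\big)^{-n-1}.
\end{equation}
In particular, $\M_0:L^p\to L^q$ whenever $p\leq q$. For $|\xi|\geq1$ we have
\begin{equation}\label{eqn:sigma}
 \hat\sigma(\xi)=\sum_\pm e^{\pm i|\xi|}a_\pm(|\xi|),\qquad |a_\pm^{(l)}(s)|\leq C_ls^{-\frac{n-1}2-l};
\end{equation}
see~\cite[Chapter~VIII]{stein93}. Let
\[ \rho=\frac{2(n+1)}{n-1} \]
be the Strichartz exponent. The pairs $(1,\infty)$, $(2,\rho)$ and $(p_n,q_n)$ all lie on the line
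\begin{equation}\label{eqn:line}
 \frac{n+1}q=(n-1)\left(1-\frac1p\right).
\end{equation}

\begin{prop}\label{prop:single}
Suppose that $(p,q)$ satisfies \eqref{eqn:line}, and that $q=\infty$, or $q=\rho$, or $n=2$ and $q>14/3$. Then for all $j\geq0$,
\begin{equation}\label{eqn:single}
 \|\M_jf\|_q\leq C2^{j(1-q_n/q)}\|f\|_p.
\end{equation}
\end{prop}

The case $q=\infty$ follows from \eqref{eqn:kernel}. The case $q=\rho$ follows from Strichartz's inequality, and is contained in \eqref{eqn:bilinear-sphere} below. The last case is the key estimate of Lee~\cite{lee}. It is obtained, by Sobolev embedding in $t$, from his sharp local smoothing inequality
\[ \|e^{it|D|}P_jf\|_{L^q(\R^2\times[1,2])}\leq C2^{j(\frac32-\frac6q)}\|f\|_p,\qquad \frac1p+\frac3q=1,\quad q>\frac{14}3. \]

The exponent $1-q_n/q$ is an affine function of $1/q$ that vanishes at $q_n$. So whenever we interpolate along \eqref{eqn:line} to the point $(p_n,q_n)$, the powers of $2^j$ cancel. If $n\geq3$, then $\rho\leq4<q_n$. If $n=2$, then $14/3<q_n=5<\rho=6$. We set
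\begin{equation}\label{eqn:p-star}
 (p_*,q_*)=(2,\rho)\quad\text{if }n\geq3,\qquad (p_*,q_*)=(19/7,19/4)\quad\text{if }n=2.
\end{equation}
Then \eqref{eqn:single} holds at $(p_*,q_*)$, and $q_*<q_n$. When we interpolate maximal operators we always linearize them first, replacing the supremum by evaluation at a measurable function $t(x)$.

\section{Proof of Theorems}\label{section:proofs}

\subsection*{Proof of Theorem~\ref{thm:vertex}}
We will prove a stronger inequality, which we will need again for Theorem~\ref{thm:sparse}.

\begin{prop}\label{prop:refined}
For all $f\in L^{p_n}$, $\sup_j\|\M_jf\|_{q_n}\leq C\|f\|_{p_n}$ and
\begin{equation}\label{eqn:refined}
 \|\Ml f\|_{q_n}\leq C\|f\|_{p_n}^{1/2}\Big(\sup_{j\geq0}\|\M_jf\|_{q_n}\Big)^{1/2}.
\end{equation}
\end{prop}

Theorem~\ref{thm:vertex} follows at once from this and Theorem~\ref{thm:known}. To prove the proposition we first work with the wave equation. Fix a real, radial function $\psi\in C_c^\infty(\R^n\setminus\{0\})$ which equals $1$ for $1/2\leq|\xi|\leq2$. For $\lambda>0$ define
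\[ W_\lambda f(x)=\lambda^{-\frac n{n+1}}\sup_{t\in\R}\big|e^{it|D|}\psi(D/\lambda)f(x)\big|. \]
Since $\frac n2-\frac n{n+1}=\frac n\rho$, if $f_\lambda(x)=\lambda^{n/2}f(\lambda x)$, then
\begin{equation}\label{eqn:scaling}
 W_{\lambda\mu}f_\lambda(x)=\lambda^{n/\rho}W_\mu f(\lambda x).
\end{equation}

\begin{lemma}\label{lemma:linear}
For every $\lambda>0$ and every cube $Q$,
\begin{gather}
 \|W_\lambda f\|_{L^{\rho,2}}\leq C\|f\|_2,\label{eqn:lorentz}\\
 \int_Q(W_\lambda f)^2\,dx\leq C\lambda^{-2/\rho}\ell(Q)\|f\|_2^2.\label{eqn:energy}
\end{gather}
\end{lemma}

\begin{proof}
Let $u(x,t)=e^{it|D|}\psi(D/\lambda)f(x)$. To prove \eqref{eqn:lorentz} we may assume by \eqref{eqn:scaling} that $\lambda=1$. A smooth measure on a compact piece of the cone $\tau=|\xi|>0$ gives mass $O(R^n)$ to balls of radius $R$, and its Fourier transform decays to order $\frac{n-1}2$. The Lorentz space form of the Stein--Tomas theorem, due to Bak and Seeger~\cite[Theorem~1.1]{BS}, then gives
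\[ \|u\|_{L^{\rho,2}(\R^{n+1})}\leq C\|f\|_2. \]
There is a fixed Schwartz function $\phi$ on $\R$ such that $u(x,\cdot)=u(x,\cdot)*\phi$. By H\"older's inequality, the sublinear map $u\mapsto\sup_t|(u(x,\cdot)*\phi)(t)|$ is bounded from $L^s(\R^{n+1})$ to $L^s(\R^n)$ for $1\leq s\leq\infty$. By real interpolation it maps $L^{\rho,2}$ to $L^{\rho,2}$. This proves \eqref{eqn:lorentz}.

For \eqref{eqn:energy}, split $\hat f$ into $2n$ pieces, each supported in one of the sets $\{\pm\xi_i\geq|\xi|/\sqrt n\}$. On such a set, replacing the variable $\xi_i$ by $|\xi|$ is an injective change of variables with Jacobian comparable to $1$. Hence, by Plancherel's theorem, for each fixed $x_i$ the corresponding part of $u$ has $L^2$ norm at most $C\|f\|_2$ in the remaining $n$ variables. Integrating in $x_i$ we get
\[ \|u\|_{L^2(Q\times\R)}\leq C\ell(Q)^{1/2}\|f\|_2. \]
The same holds for $\lambda^{-1}\partial_tu$. Since $\sup_t|u|^2\leq2\int_\R|u||\partial_tu|\,dt$ and $1-\frac{2n}{n+1}=-\frac2\rho$, we get \eqref{eqn:energy}.
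\end{proof}

The next result is the heart of the proof.

\begin{prop}\label{prop:bilinear}
There exists $\epsilon>0$ such that for all $0<\mu\leq\lambda$,
\[ \|W_\lambda f\cdot W_\mu g\|_{\rho/2}\leq C(\mu/\lambda)^\epsilon\|f\|_2\|g\|_2. \]
\end{prop}

\begin{proof}
By \eqref{eqn:scaling} we may assume that $\mu=1$ and $\|f\|_2=\|g\|_2=1$. Let $F=W_\lambda f$ and $G=W_1g$. Given $\alpha,\,\beta>0$, define
\[ X=X_{\alpha,\beta}=\{x:G(x)>\alpha,\ F(x)>\beta\}. \]
By \eqref{eqn:lorentz} this set has finite measure. We claim that, with $a=\frac4{n+1}$,
\begin{equation}\label{eqn:level}
 |X_{\alpha,\beta}|\leq C\lambda^{-a/\rho}\beta^{-a}\alpha^{a-\rho}.
\end{equation}

Choose a measurable function $t(x)$ such that the linear operator
\[ Tg(x)=\big(e^{it|D|}\psi(D)g\big)(x)\big|_{t=t(x)} \]
satisfies $|Tg|>\alpha$ on $X$. By \eqref{eqn:lorentz}, $T^*:L^{\rho'}\to L^2$ with norm bounded independently of $t(x)$. The kernel of $TT^*$ is a constant multiple of
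\[ \int_{\R^n}e^{i(x-y)\cdot\xi+i(t(x)-t(y))|\xi|}\psi(\xi)^2\,d\xi. \]
By polar coordinates and \eqref{eqn:sigma}, it is bounded by $C(1+|x-y|)^{-(n-1)/2}$.

Let $h=\chi_X\,Tg/|Tg|$. Then $\alpha|X|\leq\langle Tg,h\rangle\leq\|T^*h\|_2$. Partition $\R^n$ into a grid of cubes $Q$ of side length $R$, and let $h_Q=h\chi_Q$. In the expansion
\[ \|T^*h\|_2^2=\sum_{Q,Q'}\langle T^*h_Q,T^*h_{Q'}\rangle \]
we use the kernel bound when $Q$ and $Q'$ do not touch. When they touch we use the Cauchy--Schwarz inequality and the boundedness of $T^*$. This gives
\[ \alpha^2|X|^2\leq CR^{-\frac{n-1}2}|X|^2+C\sum_Q|X\cap Q|^{2/\rho'}. \]
Take $R=C_1\alpha^{-4/(n-1)}$, with $C_1$ so large that the first term on the right can be absorbed. Since $\frac2{\rho'}=1+\frac2{n+1}$, we conclude that
\begin{equation}\label{eqn:concentrate}
 \alpha^2|X|\leq C\sup_Q|X\cap Q|^{\frac2{n+1}}.
\end{equation}
On the other hand, $F>\beta$ on $X$, and so by \eqref{eqn:energy},
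\[ |X\cap Q|\leq C\beta^{-2}\lambda^{-2/\rho}\alpha^{-4/(n-1)}. \]
Insert this into \eqref{eqn:concentrate}. Since $2+\frac8{n^2-1}=\rho-a$, we get \eqref{eqn:level}.

\medskip

Now let $\alpha$ and $\beta$ range over the powers of $2$, and let $I_{\alpha,\beta}=(\alpha\beta)^{\rho/2}|X_{\alpha,\beta}|$. Then
\[ \int_{\R^n}(FG)^{\rho/2}\,dx\leq C\sum_{\alpha,\beta}I_{\alpha,\beta}. \]
Define $x_\alpha=\alpha|\{G>\alpha\}|^{1/\rho}$ and $y_\beta=\beta|\{F>\beta\}|^{1/\rho}$. By \eqref{eqn:lorentz},
\begin{equation}\label{eqn:l2}
 \sum_\alpha x_\alpha^2+\sum_\beta y_\beta^2\leq C.
\end{equation}
Let $\delta=\min(\alpha/\beta,\beta/\alpha)$. Since $X_{\alpha,\beta}$ is contained in each of the two level sets,
\[ I_{\alpha,\beta}\leq\delta^{\rho/2}(x_\alpha^\rho+y_\beta^\rho). \]
By \eqref{eqn:level}, and since $0<a<\rho$, we also have
\[ I_{\alpha,\beta}\leq C\lambda^{-a/\rho}(\beta/\alpha)^{\rho/2-a}\leq C\lambda^{-a/\rho}\delta^{-\rho/2}. \]
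Take the geometric mean of these two bounds with weights $\frac n{n+1}$ and $\frac1{n+1}$:
\[ I_{\alpha,\beta}\leq C\lambda^{-\frac a{(n+1)\rho}}\,\delta\,\Big(x_\alpha^{\frac{2n}{n-1}}+y_\beta^{\frac{2n}{n-1}}\Big). \]
The sum of $\delta$ over either index is bounded, and $\frac{2n}{n-1}>2$. By \eqref{eqn:l2} we can therefore sum over $\alpha$ and $\beta$. This completes the proof.
\end{proof}

\begin{remark}
Proposition~\ref{prop:bilinear} and Lemma~\ref{lemma:sum} together give
\[ \Big\|\sup_{t\in\R}|e^{it|D|}f|\Big\|_{L^\rho(\R^n)}\leq C\|f\|_{\dot H^{n/(n+1)}}. \]
This is the critical regularity, at the Strichartz exponent, in the maximal estimates of Rogers and Villarroya~\cite{RV}. See~\cite{CLL} for related endpoint results.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:refined}]
We first transfer Proposition~\ref{prop:bilinear} to spherical means. For $1\leq t\leq2$ write
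\[ a_\pm(t|\xi|)=a_\pm(|\xi|)+\int_1^t|\xi|a_\pm'(s|\xi|)\,ds. \]
Then by \eqref{eqn:sigma}, for $j\geq1$,
\[ \M_jf\leq2^{\frac{jn}{n+1}}\sum_\pm\left(W_{2^j}\big(a_\pm(|D|)P_jf\big)+\int_1^2W_{2^j}\big(|D|a_\pm'(s|D|)P_jf\big)\,ds\right). \]
Each function to which $W_{2^j}$ is applied has $L^2$ norm at most $C2^{-j(n-1)/2}\|f\|_2$. Further, $\frac n{n+1}-\frac{n-1}2=1-\frac{q_n}\rho$. Since $\rho/2>1$, Minkowski's inequality and Proposition~\ref{prop:bilinear} give, for $j,\,k\geq1$,
\begin{equation}\label{eqn:bilinear-sphere}
 \|\M_jf\cdot\M_kg\|_{\rho/2}\leq C2^{-\epsilon|j-k|}2^{(j+k)(1-q_n/\rho)}\|f\|_2\|g\|_2.
\end{equation}

Let $(p,q)=(1,\infty)$ if $n\geq3$, and $(p,q)=(p_*,q_*)$ if $n=2$. By Proposition~\ref{prop:single} and H\"older's inequality,
\[ \|\M_jf\cdot\M_kg\|_{q/2}\leq C2^{(j+k)(1-q_n/q)}\|f\|_p\|g\|_p. \]
In both cases $q_n$ lies strictly between $q$ and $\rho$. Linearize each factor and apply the bilinear Riesz--Thorin theorem. With a smaller $\epsilon>0$ we get
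\begin{equation}\label{eqn:bilinear-vertex}
 \|\M_jf\cdot\M_kg\|_{q_n/2}\leq C2^{-\epsilon|j-k|}\|f\|_{p_n}\|g\|_{p_n},\qquad j,\,k\geq1.
\end{equation}
Taking $j=k$ and $f=g$, and using the trivial bound for $\M_0$, we see that
\[ \kappa=\sup_{j\geq0}\|\M_jf\|_{q_n}\leq C\|f\|_{p_n}. \]

For $j\geq1$ let $f_j=\psi(2^{-j}D)f$ and $c_j=\|f_j\|_{p_n}$, so that $\M_jf=\M_jf_j$. The norm of $\M_jf\cdot\M_kf$ in $L^{q_n/2}$ is at most $\kappa^2$. By \eqref{eqn:bilinear-vertex} it is also at most $C2^{-\epsilon|j-k|}c_jc_k$. Hence,
\[ \|\M_jf\cdot\M_kf\|_{q_n/2}\leq C2^{-\epsilon|j-k|/2}(\kappa c_j)^{1/2}(\kappa c_k)^{1/2}, \]
and so by Lemma~\ref{lemma:sum},
\[ \Big\|\sum_{j\geq1}\M_jf\Big\|_{q_n}^{q_n}\leq C\kappa^{q_n/2}\sum_{j\geq1}c_j^{q_n/2}. \]
Since $q_n=np_n$ and $q_n\geq5$, we have $q_n/2\geq\max(p_n,2)$. By the Littlewood--Paley inequality the last sum is therefore at most $C\|f\|_{p_n}^{q_n/2}$. Also, $\|\M_0f\|_{q_n}\leq\kappa\leq C\kappa^{1/2}\|f\|_{p_n}^{1/2}$. Finally, $\sum_jP_jf$ converges to $f$ in $L^{p_n}$, where $\M$ is bounded, so $\Ml f\leq\sum_{j\geq0}\M_jf$ almost everywhere. This proves \eqref{eqn:refined}.
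\end{proof}

\subsection*{Proof of Theorem~\ref{thm:sparse}}
On the critical edges $\Ml$ gains nothing from cancellation at a small scale. However, the bad part of a Calder\'on--Zygmund decomposition also has bounded averages at that scale, and a sphere meets only a small fraction of the cubes involved. The next proposition exploits both properties.

Let $Q^*=[-2,4)^n$. For an integer $m\geq0$ let $\mathcal D_m$ be the dyadic cubes of side length $2^{-m}$ contained in $Q^*$. Given $f$ supported in $Q^*$, let $E_mf$ be the function obtained by averaging $f$ on each $Q\in\mathcal D_m$, and define
\[ \|f\|_{p,m}=\max_{Q\in\mathcal D_m}\langle f\rangle_{p,Q}. \]
Then
\begin{equation}\label{eqn:trivial}
 \|f-E_mf\|_p\leq C\|f\|_{p,m}.
\end{equation}
The Riesz--Thorin theorem holds when the domain carries these norms. Indeed, the usual analytic family $f_z=|f|^{p/p(z)}\sgn f$ satisfies $\|f_z\|_{p_i,m}\leq1$ on the two boundary lines whenever $\|f\|_{p,m}\leq1$.

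\begin{prop}\label{prop:decay}
Given $(1/p,1/q)\in\T$ with $p<q$, there exists $\epsilon>0$ such that for all $m\geq0$ and all $f$ supported in $Q^*$,
\[ \|\Ml(f-E_mf)\|_q\leq C2^{-\epsilon m}\|f\|_{p,m}. \]
\end{prop}

\begin{proof}
Let $b=f-E_mf$. We first show that for all $j\geq0$,
\begin{equation}\label{eqn:Linfty}
 \|\M_jb\|_\infty\leq C2^{j-m}\|f\|_{1,m}.
\end{equation}
Fix $x\in\R^n$ and $t\in[1,2]$. Let $d(y)=||x-y|-t|$ and $l=\min(j,m)$. Apply \eqref{eqn:kernel} to the kernel if $j\geq m$, and to its gradient if $j<m$. In both cases, for every $Q\in\mathcal D_m$,
\[ \osc_{y\in Q}K_{t,j}(x-y)\leq C2^{j+l-m}\inf_{y\in Q}\big(1+2^ld(y)\big)^{-n-1}. \]
Since $\int_Qb\,dy=0$ and $\int_Q|b|\,dy\leq2|Q|\|f\|_{1,m}$,
\[ |A_tP_jb(x)|\leq C2^{j+l-m}\|f\|_{1,m}\int_{\R^n}\big(1+2^ld(y)\big)^{-n-1}dy\leq C2^{j-m}\|f\|_{1,m}. \]
This is \eqref{eqn:Linfty}.

By Proposition~\ref{prop:single} and \eqref{eqn:trivial}, with $(p_*,q_*)$ as in \eqref{eqn:p-star},
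\[ \|\M_jb\|_{q_*}\leq C2^{j(1-q_n/q_*)}\|f\|_{p_*,m}. \]
Since $q_*<q_n<\infty$, interpolation with \eqref{eqn:Linfty} gives $\|\M_jb\|_{q_n}\leq C2^{-\epsilon m}\|f\|_{p_n,m}$, uniformly in $j$. Proposition~\ref{prop:refined} and \eqref{eqn:trivial} now give the desired inequality at $(p_n,q_n)$.

Let $Z=(1/p,1/q)$ be any other point of $\T$ with $p<q$. The segment from the vertex $(1/p_n,1/q_n)$ to $Z$ can be extended slightly beyond $Z$ inside $\T$. To see this, note that the conditions $p<q$ and $p>\frac n{n-1}$ are open. The other two conditions in \eqref{eqn:T} are affine and are equalities at the vertex, so they persist along the ray. At the far end of the extended segment the inequality holds with $\epsilon=0$, by Theorem~\ref{thm:known} and \eqref{eqn:trivial}. Interpolating with the vertex we get it at $Z$ with some $\epsilon>0$.
\end{proof}

We now prove that the condition in Theorem~\ref{thm:sparse} is sufficient. The stopping time argument is of the kind used in~\cite{lacey}. Fix $(1/p,1/q)\in\T$ with $p<q$; then $q<\infty$ by \eqref{eqn:T}. Given a dyadic cube $P$, define
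\[ \M_Pf=\chi_P\sup_{\ell(P)/2\leq t\leq\ell(P)}|A_tf|,\qquad \M^Pf=\chi_P\sup_{0<t\leq\ell(P)}|A_tf|. \]
Both depend only on the values of $f$ in $3P$. Further, $\M^{Q_0}f$ is the supremum of $\M_Pf$ over the dyadic cubes $P\subset Q_0$.

\begin{lemma}\label{lemma:recursion}
Given a bounded function $f$ and a dyadic cube $Q_0$, there exist disjoint dyadic cubes $Q_i\subset Q_0$ with $\sum_i|Q_i|\leq|Q_0|/2$, and a function $H$ supported in $Q_0$, such that
\[ \M^{Q_0}f\leq H+\sum_i\M^{Q_i}f,\qquad \langle H\rangle_{q,Q_0}\leq C\langle f\rangle_{p,3Q_0}. \]
\end{lemma}

\begin{proof}
We may assume that $f$ is supported in $3Q_0$ and that $\langle f\rangle_{p,3Q_0}=1$. Let $\mathcal B$ be the maximal dyadic cubes $Q$ such that $\langle f\rangle_{p,Q}^p>2\cdot9^n$. Let $U=\bigcup_{Q\in\mathcal B}3Q$; then $|U|\leq|Q_0|/2$. Let the $Q_i$ be the maximal dyadic subcubes of $Q_0$ that are contained in $U$. Call a dyadic cube $P\subset Q_0$ good if $P\not\subset U$, and let $H$ be the supremum of $\M_Pf$ over all good $P$. The pointwise inequality is then immediate.

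To estimate $H$, write $f=f_0+\sum_sb_s$, where
\[ b_s=\sum_{\substack{Q\in\mathcal B\\ \ell(Q)=2^s}}\left(f-\frac1{|Q|}\int_Qf\,dy\right)\chi_Q. \]
As usual, $\|f_0\|_\infty\leq C$, $\langle b_s\rangle_{p,Q}\leq C$ for every dyadic $Q$ of side length $2^s$, and
\begin{equation}\label{eqn:bad-sum}
 \sum_s\|b_s\|_p^p\leq C|Q_0|.
\end{equation}
Suppose that $P$ is good and that $Q\in\mathcal B$ meets $3P$. Then $\ell(Q)<\ell(P)$, since otherwise $P\subset3Q\subset U$. Hence, if $\ell(P)=2^k$,
\begin{equation}\label{eqn:good}
 \M_Pf\leq C+\sum_{m\geq0}\M_Pb_{k-1-m}.
\end{equation}
Rescale $P$ to $[0,2)^n$, so that $3P$ becomes $Q^*$. By Theorem~\ref{thm:vertex} and Proposition~\ref{prop:decay}, respectively,
\begin{gather*}
 \|\M_Pb_{k-1-m}\|_q\leq C|P|^{1/q}\langle b_{k-1-m}\rangle_{p,3P},\\
 \|\M_Pb_{k-1-m}\|_q\leq C2^{-\epsilon m}|P|^{1/q}.
\end{gather*}
Raise the first inequality to the power $p$, raise the second to the power $q-p$, and multiply:
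\[ \|\M_Pb_{k-1-m}\|_q^q\leq C2^{-\epsilon(q-p)m}\int_{3P}|b_{k-1-m}|^p\,dx. \]
For fixed $k$ the cubes $3P$ have bounded overlap. Therefore, by \eqref{eqn:bad-sum},
\[ \sum_k\sum_{\substack{P\text{ good}\\ \ell(P)=2^k}}\|\M_Pb_{k-1-m}\|_q^q\leq C2^{-\epsilon(q-p)m}|Q_0|. \]
In \eqref{eqn:good}, bound the supremum over $P$ of each term by the corresponding $\ell^q$ sum, and then sum over $m$. This gives $\|H\|_q\leq C|Q_0|^{1/q}$.
\end{proof}

Now let $f$ and $g$ be bounded with compact support. Choose $2^n$ congruent dyadic cubes $Q_0$, each with a vertex at the origin, that cover both supports. Take their side length larger than the diameter of the union of the supports. On the support of $g$ we then have $\M f=\sum_{Q_0}\M^{Q_0}f$. By Lemma~\ref{lemma:recursion} and H\"older's inequality,
\[ \int\M^{Q_0}f\,|g|\,dx\leq C|Q_0|\langle f\rangle_{p,3Q_0}\langle g\rangle_{q',Q_0}+\sum_i\int\M^{Q_i}f\,|g|\,dx. \]
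Iterate this inequality. After $N$ steps the remainder is at most $2^{-N}|Q_0|\|f\|_\infty\|g\|_\infty$, which tends to $0$. The cubes $Q$ that appear form a $\frac12$-sparse family, so the cubes $3Q$ form a $(2\cdot3^n)^{-1}$-sparse family. This gives the sparse bound.

\medskip

Conversely, suppose that $\M$ satisfies a $(p,q')$ sparse bound with $p<q$. Fix balls $B_1,\,B_2$ with disjoint closures, and let $f$ and $g$ be supported in $B_1$ and $B_2$. Only cubes that meet both balls contribute to the sparse sum, and they satisfy $\ell(Q)\geq c$. By sparseness, for each $k$ there are at most $C$ such cubes with $2^k\leq\ell(Q)<2^{k+1}$. Each contributes at most $|Q|^{1/q-1/p}\|f\|_p\|g\|_{q'}$. Since $p<q$, the sum over $k$ converges. By duality the hypothesis of Lemma~\ref{lemma:examples} holds, and so $(1/p,1/q)\in\T$. This completes the proof.

\subsection*{Proof of Theorem~\ref{thm:variable}}
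We will use a standard consequence of the second inequality in \eqref{eqn:LH}: if $0\leq h\leq1$, then
\begin{equation}\label{eqn:infinity}
 h^{p(x)}\leq Ch^{p_\infty}+(e+|x|)^{-n-1},\qquad h^{p_\infty}\leq Ch^{p(x)}+(e+|x|)^{-n-1}.
\end{equation}
This is trivial if $h\leq(e+|x|)^{-n-1}$; otherwise $h^{-|p(x)-p_\infty|}\leq e^{(n+1)C_\infty}$.

Suppose first that $\M$ is bounded on $\Lp$. Assume that $p(x_0)\leq\frac n{n-1}$ for some $x_0$. By the first inequality in \eqref{eqn:LH}, the functions $f_N(\cdot-x_0)$ from \eqref{eqn:stein} are uniformly bounded in $\Lp$. Their maximal functions increase to infinity, which is impossible. Next, if $f=\chi_{B(0,1)}$, then $\M f(x)\geq c|x|^{1-n}$ for $|x|\geq2$. By \eqref{eqn:infinity} this forces $p_\infty>\frac n{n-1}$. Since $\pp$ is continuous, $p_-$ either is a value of $\pp$ or equals $p_\infty$. Hence $p_->\frac n{n-1}$.

If $p_-=p_+$, the other two conditions in \eqref{eqn:variable} follow from this one. Otherwise, choose small balls $B_1,\,B_2$ with disjoint closures such that $p=p_+(B_1)$ is close to $p_-$ and $q=p_-(B_2)$ is close to $p_+$. For $f$ supported in $B_1$,
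\[ \|\M f\|_{L^q(B_2)}\leq C\|\M f\|_\pp\leq C\|f\|_\pp\leq C\|f\|_p. \]
By Lemma~\ref{lemma:examples}, $(1/p,1/q)\in\T$. Letting $p\to p_-$ and $q\to p_+$ we get \eqref{eqn:variable}.

\medskip

Now suppose that \eqref{eqn:variable} holds, that is, $(1/p_-,1/p_+)\in\T$. We may assume that $p_-<p_+$. Fix $f$ with $\|f\|_\pp\leq1$. For a number $\tau>0$ to be chosen, let $\M^{<}$ and $\M^{>}$ be the maximal operators over the radii $t<\tau$ and $t\geq\tau$.

We first treat the small radii, where the oscillation of $\pp$ is not seen. If $p=q\in[p_-,p_+]$, all three inequalities in \eqref{eqn:T} are strict. By compactness there exists $\eta>0$ with the following property: for every $a\in[p_-,p_+]$ there is $(1/r,1/s)\in\T$ with $r<a-\eta$ and $a+\eta<s$. Choose $\tau$ so that $|p(x)-p(y)|\leq\eta/2$ whenever $|x-y|\leq\tau$. Choose finitely many $a_i\in[p_-,p_+]$ such that the sets
\[ U_i=\{x:|p(x)-a_i|\leq\eta/2\} \]
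cover $\R^n$, and let $V_i=\{x:|p(x)-a_i|\leq\eta\}$. Let $p_i(\cdot)$ be the truncation of $\pp$ to the interval $[a_i-\eta,a_i+\eta]$. Then $p_i(\cdot)\in LH$ and $p_i(\cdot)=\pp$ on $V_i$. On $U_i$ we have $\M^{<}f\leq\M(f\chi_{V_i})$. Hence, by Corollary~\ref{cor:weighted},
\[ \|\chi_{U_i}\M^{<}f\|_\pp\leq\|\M(f\chi_{V_i})\|_{p_i(\cdot)}\leq C\|f\chi_{V_i}\|_{p_i(\cdot)}\leq C. \]
Summing over $i$ gives $\|\M^{<}f\|_\pp\leq C$.

For the large radii, let $f_1=f\chi_{\{|f|>1\}}$ and $f_2=f-f_1$. Then $\|f_1\|_{p_-}\leq1$, and so $\|\M f_1\|_{p_-}\leq C$ by the theorems of Stein and Bourgain. Apply Theorem~\ref{thm:vertex} at the point $(1/p_-,1/p_+)$, rescaled to the radii in $[2^k\tau,2^{k+1}\tau]$. This gives
\[ \|\M^{>}f_1\|_{p_+}\leq C\sum_{k\geq0}(2^k\tau)^{n/p_+-n/p_-}\|f_1\|_{p_-}\leq C. \]
Since $h^{p(x)}\leq h^{p_-}+h^{p_+}$ for all $h\geq0$, it follows that $\|\M^{>}f_1\|_\pp\leq C$.

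Finally, $|f_2|\leq1$, so by \eqref{eqn:infinity}, $\|f_2\|_{p_\infty}\leq C$. Since $p_\infty\geq p_->\frac n{n-1}$, we have $\|\M f_2\|_{p_\infty}\leq C$. Moreover, $\M f_2\leq1$, so a second application of \eqref{eqn:infinity} gives $\|\M f_2\|_\pp\leq C$. Together these estimates show that $\|\M f\|_\pp\leq C$, and the proof is complete.

\end{document}
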